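\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}
\newcommand{\rr}{\mathbb{R}}\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}\newcommand{\alg}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\sHom}{\mathcal{H}om}\newcommand{\tU}{\widetilde{U}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sign}{sign}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ev}{ev}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
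\numberwithin{equation}{section}

\begin{document}
\title{A Signature Theorem for Legendrian Contact Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Legendrian submanifold $L\subset\rr^{8k-1}$ with a real augmentation,
duality gives a symmetric form on the middle linearized contact cohomology.
We prove that its signature is the Hirzebruch signature defect of $L$, a
classical invariant. This refines the duality exact sequence of Ekholm,
Etnyre and Sabloff, and it raises the Arnold bound on the number of Reeb
chords by the absolute value of the defect. Over $\qq$, the form determines
the smooth structure of a Legendrian homotopy sphere in $bP_{4k}$. The same
argument shows that no exotic sphere in $bP_{4k}$ has a Lagrangian embedding
in $T^*S^{4k-1}$.
\end{abstract}
\maketitle

\section{Introduction}

A closed Legendrian $n$-manifold $L$ in the standard contact $\rr^{2n+1}$ has
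a Chekanov--Eliashberg algebra $\alg(L)$. This is a differential graded
algebra (DGA), free on the Reeb chords of $L$, whose differential counts
holomorphic disks. An augmentation reduces it to a finite complex $Q(L)$,
whose cohomology has a product $H^i\otimes H^j\to H^{i+j+1}$ \cite{CKESW}.

Ekholm, Etnyre and Sabloff \cite[Theorem 1.1]{EESa} placed the homology and
cohomology of $Q(L)$ in a long exact sequence with $H_*(L)$. It has the shape
of the sequence of a compact manifold $W$ with boundary $L$, whether or not
the augmentation comes from a Lagrangian filling. When $n=4k-1$, an actual
filling obeys a further constraint. Since $TW\otimes\cc$ is trivial,
Hirzebruch's theorem forces the signature of $W$ to equal the \emph{signature
defect} $\delta(L)\in\qq$. This number depends only on the oriented manifold
$L$ and the trivialization of $TL\otimes\cc$; see Section~\ref{ss:defect}.
For a Legendrian $S^3$ or $S^7$ with rotation class $a\in\pi_n(U)=\zz$, it is
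$\pm a/3$ or $\pm14a/15$, respectively.

Our main result is that every real augmentation obeys the same constraint.
Throughout, $n=4k-1$ with $k\ge1$, and augmentations are graded.

\begin{thm}\label{thm:main}
Let $L\subset\rr^{2n+1}$ be a closed, connected, spin Legendrian submanifold
with vanishing Maslov class and nondegenerate Reeb chords. Let $\ff$ be $\rr$
or a number field contained in $\rr$, and linearize $\alg(L)$ by an
augmentation with values in $\ff$. There are a class $\lambda\in H_n(Q(L))$
and an exact sequence
\[
\cdots\to H_{j+1}(L)\xrightarrow{\sigma_*}H^{n-j-1}(Q(L))
\xrightarrow{D}H_j(Q(L))\xrightarrow{\rho_*}H_j(L)\to\cdots
\]
with $\rho_*\lambda=[L]$,
$\la\sigma_*\gamma,\alpha\ra=\gamma\bullet\rho_*\alpha$ and
$\la x,Dy\ra=\la xy,\lambda\ra$. Moreover:
\begin{enumerate}
\item The form $B(x,y)=\la xy,\lambda\ra$ on $H^{2k-1}(Q(L))$ is symmetric,
and its radical is the image of $\sigma_*$.
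\item Its signature is
\[ \sign B=\delta(L). \]
The same holds with $\lambda$ replaced by any class $\lambda'$ that gives a
symmetric form and satisfies $\la\sigma_*[\mathrm{pt}],\lambda'\ra=1$.
\end{enumerate}
\end{thm}

The line spanned by $\sigma_*[\mathrm{pt}]$ consists of the classes in
$H^n(Q(L))$ whose products all vanish. Hence $|\delta(L)|$ can be read off
from the linearized cohomology ring of any real augmentation.

The sequence of \cite{EESa} has been extended to pairs of augmentations
\cite{BC} and to matrix representations \cite{DG}. It has been lifted to
Calabi--Yau structures on the DGA of a sphere \cite{Le} and on the
augmentation category of a knot \cite{Ch,MS}; see \cite{MS} also for
announced work of Dimitroglou Rizell and Legout. For sheaves, Li \cite{Li}
derived the sequence from Sato's triangle, and Kuo and Li \cite{KL}
constructed a strong relative Calabi--Yau structure. Given the known
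comparison between the DGA and sheaves, the sequence above and part (1) are
essentially contained in that work. The new assertion is (2). It is not a
formal consequence of a Calabi--Yau structure: the cochains on any oriented
manifold bounded by $L$ carry one, with arbitrary signature.

Theorem~\ref{thm:main} concerns $\rr^{2n+1}$ with $n\equiv3\pmod 4$, whereas
\cite{EESa} treats horizontally displaceable Legendrians of all dimensions.
We construct the maps by means of sheaves and do not compare them with the
disk counts of \cite{EESa}.

The duality sequence implies $c_j+c_{n-j}\ge b_j$, where $c_j$ is the number
of Reeb chords of degree $j$ and $b_j$ is the $j^{\rm th}$ rational Betti
number \cite[Theorem 1.2]{EESa}. The signature adds a term that depends on the
rotation class.

\begin{thm}\label{thm:arnold}
Let $L$ be as in Theorem~\ref{thm:main}, and suppose that $\alg(L)$ has an
augmentation to some field of characteristic zero. Then $\delta(L)\in\zz$ and
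\[ c_{2k-1}+c_{2k}\ge b_{2k-1}+|\delta(L)|. \]
The total number of Reeb chords is at least $\frac12\sum b_j+|\delta(L)|$.
\end{thm}

The form also detects smooth structures. Recall that for $k\ge2$, a homotopy
sphere in $bP_{4k}$ is determined by the signature of any parallelizable
manifold that it bounds \cite{KM}.

\begin{thm}\label{thm:spheres}
Let $L$ be a homotopy $n$-sphere that bounds a parallelizable manifold.
\begin{enumerate}
\item If $L$ is embedded as a Legendrian in $\rr^{2n+1}$ and has an
augmentation to $\qq$, then $L$ bounds a parallelizable manifold of signature
$\sign B$.
\item If $L$ has a Lagrangian embedding in $T^*S^n$, then $L$ is
diffeomorphic to $S^n$.
\end{enumerate}
\end{thm}

Earlier restrictions on Lagrangian homotopy spheres in $T^*S^n$
\cite{Ab,EKS,AACK,AG} concern their classes modulo $bP_{n+1}$, and so are
silent for $n=7$. Part (2) excludes all exotic $7$-spheres. By \cite{EKS}, a
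homotopy sphere of odd dimension at least $5$ whose cotangent bundle is
symplectomorphic to that of the standard sphere lies in $bP$. In dimension
$4k-1$ it is therefore standard.

The idea of the proof is as follows. An augmentation gives a sheaf on
$\rr^{n+1}$. A union of copies of $L$ and of its mirror image bounds a
Legendrian $W$ in one more dimension. We join the sheaves to $W$ and obtain a
``sheaf modulo local systems'' on $S^{4k+1}$, whose signature measures the
failure of (2). Such an object is a map from $S^{4k+1}$ to Waldhausen's
$S$-construction, so it has a class in $K_{4k}(\ff)$. For a number field this
group is torsion, and bordism invariance makes the signature vanish.
Relations between $K$-theory and constructible sheaves or families of filtered
complexes appear in \cite{Be,Ig}, and for Legendrians with generating
families in \cite{AGIS}. Legendrian cobordism groups were studied in
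\cite{Au}, and immersed fillings for augmentations of knots in \cite{PR}.

Section~\ref{s:back} lists the results we quote. Section~\ref{s:alg} defines
the signature of a sheaf and states a formula for it, from which
Section~\ref{s:dual} deduces Theorem~\ref{thm:main}. The applications are in
Section~\ref{s:app}. The formula is proved in Section~\ref{s:proof}, and
Appendix~\ref{s:fr} supplies a fact about framings needed for
Theorem~\ref{thm:spheres}.

\section{Background Notions}\label{s:back}

Unless stated otherwise, $\ff\subset\rr$ is a number field. Categories are
$\ff$-linear stable $\infty$-categories, all functors are derived, and $\Perf$
denotes perfect complexes over $\ff$. We view $\rr^{2n+1}=J^1(\rr^n)$ as an
open subset of the cosphere bundle $S^*\rr^{n+1}$.

\subsection{The Signature Defect}\label{ss:defect}

The cone over a Legendrian $L\subset S^*\rr^{n+1}$ is Lagrangian in
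$\cc^{n+1}$. This gives a stable trivialization of $TL\otimes\cc$, the
\emph{complex framing}. Equivalently, it lifts the stable tangent bundle to a
Gauss map $L\to U/O$. Let $\tU$ be the $2$-connected cover of $U/O$. The Gauss
map lifts to $\tU$ exactly when the Maslov class and $w_2(L)$ vanish. A lift
induces an orientation, and both orientations occur.

For $L$ closed and oriented, choose a compact oriented $W$ bounded by $m\ge1$
copies of $L$. The complex framing defines relative classes
$p_j=(-1)^jc_{2j}(TW\otimes\cc)\in H^{4j}(W,\partial W)$. Set
\[
\delta(L)=\tfrac1m\bigl(\sign W-\la\mathcal{L}_k(p_1,\dots,p_k),
[W,\partial W]\ra\bigr),
\]
where $\mathcal{L}_k$ is the Hirzebruch polynomial. By the signature theorem
and Novikov additivity, this is independent of $W$. It equals $\sign(W)/m$ if
the complex framing extends over $W$, and it is unchanged when the complex
framing is conjugated.

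\subsection{Sheaves and Microsheaves}

Let $N$ be an analytic manifold and $\pi\colon S^*N\to N$ the projection.
Microsupports are taken in $S^*N$. We write $\mu\Sh$ for the sheaf of
categories of microsheaves on $S^*N$ and $\mu F$ for the microlocalization of
a sheaf $F$, and we put $D'F=\sHom(F,\ff)$. A microsheaf on a Legendrian is
\emph{simple} if its microstalks have total dimension one. A Legendrian is
\emph{generic} if it is real analytic and $\pi$ is finite-to-one on it. A
closed Legendrian becomes generic after a $C^\infty$-small isotopy: finite
multiplicity of $\pi$ is an open and dense condition, and analytic
approximation is provided by \cite[Chapter 6]{CE}. We use the following facts.

\begin{itemize}
\item[(S1)] Morphisms in $\mu\Sh$ are given by $\mu hom$. If $F$ is
constructible for a triangulation and has perfect stalks, there is Sato's
triangle \cite[\S4.4, \S6.1]{KS}
\[ D'F\otimes F'\to\sHom(F,F')\to\pi_*\mu hom(F,F'). \]
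Duality commutes with microlocalization up to the antipodal map.

\item[(S2)] For an analytic Legendrian $L$, there is a subanalytic
stratification along whose strata all sheaves with microsupport in $L$ are
locally constant \cite[\S8.4]{KS}. If $L$ is smooth and $\pi|_L$ is proper
and finite, every microsheaf on $L$ is, locally on $N$, the microlocalization
of a sheaf with microsupport in $L$ \cite[Part 10]{Gu}. On a connected open
set, a constructible sheaf with perfect microstalks and one perfect stalk has
perfect stalks, by the microlocal Morse lemma.

\item[(S3)] Let $L\subset S^*\rr^N$ be a smooth Legendrian. A simple
microsheaf $G$ on $L$ has $\mu hom(G,G)=\ff_L$. If $L$ is connected, any other
simple microsheaf is a shift of $G\otimes V$ for a rank one local system $V$.
A lift of the Gauss map to $\tU$ determines a simple microsheaf defined over
$\zz$, compatibly with restriction, isotopy and products with $\rr$. For the
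conormal lift of an immersed cooriented hypersurface, with the evident lift
to $\tU$, it is given locally by the constant sheaf on the closed positive
side. See \cite[Part 10]{Gu} and \cite{Jin,NS}.

\item[(S4)] A compactly supported contact isotopy induces equivalences on
sheaves and on microsheaves that commute with $\mu$ and move microsupports by
the isotopy \cite{GKS,NS}.
\end{itemize}

\subsection{From Augmentations to Sheaves}\label{ss:compare}

Let $L$ be as in Theorem~\ref{thm:main}, perturbed to be generic. Let
$\alg_\Omega$ be its DGA with loop space coefficients \cite{EL}. It is freely
generated over $C_*(\Omega L)$ by the Reeb chords, and $\alg(L)$ is obtained
from it by the trivial homomorphism $C_*(\Omega L)\to\ff$.

\begin{thm}[Asplund--Ekholm; Ganatra--Pardon--Shende]\label{thm:compare}
Modules over $\alg_\Omega$ are equivalent to compactly supported sheaves on
$\rr^{n+1}$ with microsupport in $L$. Modules over $C_*(\Omega L)$ are
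equivalent to microsheaves on $L$, with the underlying complex corresponding
to the microstalk. Under these equivalences, restriction of scalars is $\mu$.
\end{thm}

Here \cite[Theorems 1.1 and 1.2, and \S1.2]{AE} identifies
$C_*(\Omega L)\subset\alg_\Omega$ with the wrapped Floer algebras of a fiber
of $T^*L$ and of the linking disk of $L$. The passage to sheaves is
\cite[Corollary 6.15]{GPS}, together with \cite[Theorem 1.4]{GPS} and the
commutative square following it. The choice between left and right modules
will not matter.

Let $E=\ff^r$ be a representation of $\alg(L)$. It gives a sheaf $F$ with
perfect stalks and $\mu F\cong G^{\oplus r}$, where $G$ is simple. The fibers
of the algebra maps
\[
\End_{\alg(L)}(E)\to\End_\ff(E)\quad\text{and}\quad
\End_{\alg_\Omega}(E)\to\End_{C_*(\Omega L)}(E)
\]
agree. Indeed, both are the shifted complex of derivations into $\End_\ff(E)$
that vanish on the coefficient ring. Consequently:
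\begin{itemize}
\item[(S5)] The fiber $I$ of $\End(F)\to\End(\mu F)$ is computed by a complex
with one copy of $\End_\ff(E)$ in degree $j+1$ for each chord of degree $j$.
For $r=1$ we have $H^{j+1}(I)=H^j(Q(L))$, compatibly with products. This fixes
our sign convention for the product.
\end{itemize}

\section{Algebraic Framework}\label{s:alg}

\subsection{Sheaves Modulo Local Systems}

For a finite poset $P$, let $\Sh(P)$ be the category of functors $P\to\Perf$.
For $s\in P$ put $P_s=\{s'\ge s\}$, and let $\cT_s$ be the Verdier quotient of
$\Sh(P_s)$ by the constant functors. Define
\[ \cT(P)=\lim_{s\in P}\cT_s. \]
Order-preserving maps induce pullback functors. The constant functor $\ff$ on
$P_s$ corepresents evaluation at $s$. Hence $\cT_s$ is equivalent to the
category of functors vanishing at $s$, and there is a triangle
\begin{equation}\label{e:quot}
\Hom(F,\ff)\otimes\Hom(\ff,F')\to\Hom(F,F')\to\Hom_{\cT_s}(F,F').
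\end{equation}

We identify a finite polyhedral complex $K$ with its poset of cells. Then
$\Sh(K)$ consists of the $K$-constructible sheaves with perfect stalks, and
$K_s$ is the open star of $s$. An object $\cG\in\cT(K)$ has a sheaf of
endomorphism algebras $\cE$, given by $s\mapsto\End(\cG_s)$. Wherever $\cG$ is
represented by a sheaf $F$, \eqref{e:quot} becomes a triangle of
$\cH$-bimodules
\begin{equation}\label{e:tri}
\cI\xrightarrow{i}\cH\xrightarrow{p}\cE\xrightarrow{d}\cI[1],
\qquad \cI=D'F\otimes F,\quad\cH=\sHom(F,F).
\end{equation}
In particular, subdividing $K$ does not change $\cE$.

\begin{lem}\label{l:micro}
Let $K$ triangulate a closed analytic manifold $N$. Suppose that a microsheaf
$G$ is, locally on $N$, the microlocalization of a $K$-constructible sheaf
with perfect stalks. Then $G$ comes from a unique object of $\cT(K)$, and
$\cE=\pi_*\mu hom(G,G)$ as sheaves of algebras.
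\end{lem}

\begin{proof}
The $\cT_s$ are the stalks of a constructible sheaf of categories on $N$ with
global sections $\cT(K)$. Since $\mu$ kills constant sheaves, it maps this
sheaf to $\pi_*\mu\Sh$. The map is fully faithful on the stalk at each point
$x$. To see this, choose a representative $F'$ with $F'_x=0$; then both
morphism complexes are $\sHom(F,F')_x$, by \eqref{e:quot} and (S1). The
hypothesis says that $G$ is a section of the essential image.
\end{proof}

\subsection{The Trace}

The localization sequence in Hochschild homology \cite{Ke} gives maps
\[ \End(\cG_s)\to HH(\cT_s)\to HH(\Perf)[1]=\ff[1]. \]
They are natural in $s$ and under pullback, so they define a map of sheaves
$\tr\colon\cE\to\ff[1]$. This is a local form of Amiot's trace on a Verdier
quotient \cite{Am}; compare \cite{KL}.

\begin{lem}\label{l:trace}
The pairing $\cE\otimes\cE\to\ff[1]$ given by $\tr(ab)$ is graded symmetric.
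In the situation of \eqref{e:tri}, $\tr=\ev\circ d$, where
$\ev\colon\cI\to\ff$ is evaluation. If $U\subset|K|$ is an open union of cells
and an oriented topological $\ell$-manifold, then $\int_U\tr(ab)$ is a perfect
pairing between $H^j_c(U;\cE)$ and $H^{\ell-1-j}(U;\cE)$.
\end{lem}

\begin{proof}
The two orders of multiplication are the two face maps from degree one of the
cyclic bar construction. They are therefore naturally homotopic as maps to
$HH$, which gives symmetry. The localization sequence results from applying
$HH(\Sh(K_s);-)$ to the bimodules in \eqref{e:quot}. Its first term is
identified with $\End(\ff)$ by composition, so $\tr=\ev\circ d$.

By Verdier duality, it remains to show that $\cE\to(D'\cE)[1]$ is an
isomorphism on $U$. This is a local question, so we may use \eqref{e:tri}.
Consider
\[
\begin{CD}
\cI@>i>>\cH@>p>>\cE@>d>>\cI[1]\\
@VVV@VVV@VVV@VVV\\
D'\cH@>>>D'\cI@>>>(D'\cE)[1]@>>>(D'\cH)[1].
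\end{CD}
\]
The lower row is dual to the upper one, and the vertical maps send $a$ to
$\ev(a\,\cdot)$ or $\tr(a\,\cdot)$. The first square commutes because
$i(x)y=x\,i(y)$. The other two commute up to sign because $d$ is left and
right $\cH$-linear. The second vertical map is the isomorphism
$\sHom(F,F)=\sHom(F,D'D'F)=D'(D'F\otimes F)$, and the first is its dual. Now
apply the five lemma.
\end{proof}

\subsection{The Signature of a Sheaf}

Call a compactly supported sheaf $F$ on $\rr^{n+1}$ \emph{admissible of rank
$r$} if:
\begin{itemize}
\item its microsupport is a closed, connected, oriented, generic Legendrian
$L$ with vanishing Maslov class and $w_2(L)=0$; and
\item $\mu F\cong G^{\oplus r}$ with $G$ simple.
\end{itemize}
We also allow finite sums of such sheaves supported in disjoint balls. Put
$A=\End(F)$ and $C=\End(\mu F)$, and let $I$ be the fiber of $A\to C$. Then
$H^*(C)=H^*(L)\otimes M_r(\ff)$. By Lemma~\ref{l:micro}, the sequence
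\begin{equation}\label{e:les}
\cdots\to H^j(I)\xrightarrow{i}H^j(A)\xrightarrow{p}H^j(C)
\xrightarrow{d}H^{j+1}(I)\to\cdots
\end{equation}
is the cohomology sequence of \eqref{e:tri}.

\begin{lem}\label{l:lambda}
There is a functional $\lambda\colon H^{4k}(I)\to\ff$ such that
\begin{itemize}
\item[(a)] $\lambda(xa)=(-1)^{|a||x|}\lambda(ax)$ is a perfect pairing between
$H^j(I)$ and $H^{4k-j}(A)$;
\item[(b)] $\lambda(dc)=\int_L\Tr c$ for $c\in H^n(C)$.
\end{itemize}
The form $\lambda(xy)$ on $H^{2k}(I)$ is symmetric, and its radical is the
image of $d$. If $\lambda'$ satisfies {\rm(b)} and $\lambda'(xy)$ is symmetric
on $H^{2k}(I)$, then the two forms have the same signature.
\end{lem}

\begin{proof}
For existence we may take $L$ connected. The functional $\int\ev$ satisfies
(a) by Verdier duality. By Lemma~\ref{l:trace}, its composite with $d$ is a
nonzero functional on $H^n(C)\cong M_r(\ff)$ that kills commutators. Rescaling
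gives (b). Since $xy=i(x)y=x\,i(y)$, property (a) shows that the form is
symmetric with radical $\ker i$.

By (a), $\lambda'=\lambda((1+v)\,\cdot)$ for some $v\in H^0(A)$. By (b),
$\int_L\Tr(p(v)c)=0$ for all $c$, so $p(v)=0$. If $f$ is a polynomial with
$f(0)\ne0$, the cone of $f(v)$ therefore has empty microsupport. It also has
compact support, so it vanishes and $f(v)$ is invertible. As $H^0(A)$ is
finite-dimensional, $v$ is nilpotent. Thus the real symmetric forms
$\lambda((1+tv)xy)$, $0\le t\le1$, have constant rank and hence constant
signature.
\end{proof}

Denote this signature by $\sign F$. By the lemma, it depends only on the
algebra map $A\to C$ and the functional $\int_L\Tr$. It is therefore unchanged
by shifts and by the equivalences (S4). The dual $D'F$ has as microsupport the
antipodal image $L^a$, which we orient as $L$. Duality replaces $A\to C$ by
its opposite, so $\sign D'F=\sign F$.

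\begin{thm}\label{thm:sheaf}
If $F$ is admissible of rank $r$ with microsupport $L$, then
$\sign F=r\,\delta(L)$.
\end{thm}

The proof occupies Section~\ref{s:proof}.

\section{The Duality Sequence and Its Signature}\label{s:dual}

We prove Theorem~\ref{thm:main}. First let $\ff$ be a number field, and let
$F$ be the rank one sheaf attached to the augmentation in
Section~\ref{ss:compare}. By (S5), Lemma~\ref{l:lambda}(a) and Poincar\'e
duality,
\[
H^{n-j}(I)=H^{n-j-1}(Q(L)),\quad H^{n-j}(A)=H_j(Q(L)),\quad
H^{n-j}(C)=H_j(L).
\]
These identifications turn \eqref{e:les} into the required sequence, with
$\sigma_*=d$, $D=i$ and $\rho_*=p$. The functional $\lambda$ corresponds to
$1\in H^0(A)$, so $\rho_*\lambda=[L]$. We have
$\la x,Dy\ra=\lambda(x\,i(y))=\lambda(xy)$. We also have
\begin{equation}\label{e:adj}
\lambda(dc\cdot a)=\pm\lambda\bigl(d(c\cdot p(a))\bigr)
=\pm\int_L\Tr(c\cdot p(a)),
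\end{equation}
with a sign depending only on degrees, which we absorb into $\sigma_*$. This
gives the adjointness of $\sigma_*$ and $\rho_*$. Parts (1) and (2) now follow
from Lemma~\ref{l:lambda} and Theorem~\ref{thm:sheaf}.

For a fixed $L$, the DGA is given by finitely many polynomials with integer
coefficients. The assertion that the theorem holds for every augmentation is
then a first-order sentence about the ordered field $\ff$. It is true for the
field of real algebraic numbers, since any finitely many of these lie in a
real number field. By Tarski's transfer principle for real closed fields, it
is true for $\rr$. \qed

\section{Applications and Examples}\label{s:app}

\subsection{Proof of Theorem~\ref{thm:arnold}}

By the Nullstellensatz, there is an augmentation with values in
$\overline{\qq}\subset\cc$. It takes values in $E=\ff(\sqrt{-1})$ for some
real number field $\ff$. Regard $E$ as a representation of rank two over
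$\ff$, with sheaf $F$. Multiplication by $\sqrt{-1}$ gives $J\in H^0(A)$ with
$J^2=-1$. Conjugation by $J$ is an involution of \eqref{e:les} that preserves
products and $\lambda$. Denote its eigenspaces by subscripts $\pm$. They are
orthogonal.

Left multiplication by $J$ negates the form on $H^{2k}(I)_+$, so the signature
there is zero. On $H^{2k}(I)_-$ it is an isometric complex structure, so the
signature there is even. By Theorem~\ref{thm:sheaf} the latter signature is
$2\delta(L)$. Hence $\delta(L)\in\zz$.

The matrices anticommuting with $J$ form a plane in $M_2(\ff)$. Thus
$\dim H^j(C)_-=2b_j$, and $\dim H^{j+1}(I)_-\le2c_j$ by (S5). Let $e_j$ be the
rank of $d$ on $H^j(C)_-$. By \eqref{e:adj}, $e_{n-j}$ is the rank of $p$ on
$H^j(A)_-$, so exactness gives $e_j+e_{n-j}=2b_j$. We have $2c_j\ge e_j$ for
all $j$. Since the image of $d$ is the radical of the form, we also have
$2c_{2k-1}\ge e_{2k-1}+2|\delta(L)|$. Adding these inequalities proves the
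theorem. \qed

\subsection{Proof of Theorem~\ref{thm:spheres}}

\begin{lem}\label{l:bp}
Let $F$ be admissible of rank one over $\qq$. Suppose that its microsupport
$L$ is a homotopy sphere bounding a parallelizable manifold. Then $L$ bounds a
parallelizable manifold of signature $\sign F$.
\end{lem}

\begin{proof}
Let $\phi$ be a null-bordant stable framing of $L$. The complex framing of $L$
differs from $\phi\otimes\cc$ by some $a\in\pi_n(U)=\zz$. The map
$\pi_n(O)\to\pi_n(U)$ is multiplication by $e\in\{1,2\}$. Let $j\in\pi_n^s$ be
the image of the generator of $\pi_n(O)$ under the $J$-homomorphism; it has
even order. The unit map $u\colon\pi_n^s\to K_n(\qq)$ is injective on the
subgroup generated by $j$. This is Quillen's theorem \cite{Qu} for $K_n(\zz)$,
combined with Soul\'e's theorem that $K_n(\zz)$ injects into $K_n(\qq)$
\cite[\S V.6]{We}.

Since $L$ is simply connected, $\mu F$ is a shift of the microsheaf determined
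by any lift of the Gauss map. Changing the complex framing of $S^n$ gives a
homomorphism from $\pi_n(U)$ to the bordism group $\Omega_n(\tU)$ of
Section~\ref{ss:fill}. It sends $a$ to $[L]$, and it sends $e$ to the image of
$j$. Thus $e[L]$ is the image of $aj$. Proposition~\ref{p:unit}, applied to
$e$ copies of $F$, gives $u(aj)=0$. So $aj=0$, and $a$ is even.

It follows that the complex framing is the complexification of a stable
framing of $L$ with bordism class $(a/e)j$. Proposition~\ref{p:unit}, now
applied to $F$, shows that this class is zero. So the framing extends over a
connected manifold $W$ bounded by $L$, and $\sign W=\delta(L)=\sign F$.
\end{proof}

Part (1) of the theorem follows at once. For (2) we may assume $k\ge2$. Lift
the Lagrangian to a Legendrian in $J^1(S^n)\subset S^*(S^n\times\rr)$ and
perturb it to be generic. Guillermou \cite[Parts 12 and 13]{Gu} constructs a
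sheaf $F$ on $S^n\times\rr$ that is simple along this Legendrian, zero for
$z\ll0$, and constant of rank one for $z\gg0$. He also shows that restriction
to $z\gg0$ is an isomorphism on $\End(F)$.

Identify $S^n\times\rr$ with $\rr^{n+1}\setminus0$ by $z=-\log|x|$, and extend
$F$ as a constant sheaf across the origin. The extension is admissible, and
Mayer--Vietoris gives $H^*(A)=\qq$. Then $H^{2k}(I)=0$ by
Lemma~\ref{l:lambda}(a). By Lemma~\ref{l:bp}, $L$ bounds a parallelizable
manifold of signature zero, so it is standard \cite{KM}. \qed

\subsection{Examples}

\begin{exam}[Three-spheres]
By Theorem~\ref{thm:spheres}(1) and Rokhlin's theorem, a Legendrian
$S^3\subset\rr^7$ with a rational augmentation has $\delta\in16\zz$, so its
rotation class is divisible by $48$. All these values occur. Remove a ball
from the connected sum of $m$ K3 surfaces. The result is parallelizable, so it
is a Lagrangian filling of some Legendrian sphere by \cite{EGL}. That sphere
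has a rational augmentation and $\delta=\pm16m$. By Theorem~\ref{thm:arnold},
every Legendrian in its regular homotopy class with an augmentation in
characteristic zero has at least $16m+1$ chords. The bound of \cite{EESa} is
one chord, and without an augmentation at most two are needed \cite{EEMS}.
\end{exam}

\begin{exam}[Exotic spheres]
Let $L$ be a Legendrian exotic sphere in $bP_{4k}$. If it has no chord of
degree $1$, then sending all chords to zero is an augmentation.
Theorem~\ref{thm:spheres}(1) shows that $\sign B$ is a nonzero multiple of
$8$, so $L$ has at least eight chords of degree $2k-1$. In particular, if an
immersion of such a sphere as a Lagrangian in $\cc^n$ has a single transverse
double point, then that point has degree $1$. This complements \cite{ES},
where the obstruction vanishes on $bP_{4k}$.
\end{exam}

\section{Proof of the Signature Formula for Sheaves}\label{s:proof}

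We first show that signatures vanish on $S^{4k+1}$. We then construct a
Legendrian filling and use it to reduce Theorem~\ref{thm:sheaf} to that case.

\subsection{The classifying map}\label{ss:class}

Let $\cS_m$ be the space of objects of $\Sh([m])/\Perf$, the quotient by
constant functors. Sending $F$ to the diagram of cones of the maps
$F(a)\to F(b)$ identifies $\cS_\bullet$ with Waldhausen's $S$-construction on
$\Perf$. Its realization $|\cS|$ is a connected infinite loop space with
$\pi_{j+1}|\cS|=K_j(\ff)$ \cite{Wa,We}. Write $NP$ for the nerve of a poset.

\begin{lem}\label{l:class}
Restriction to chains identifies the space of objects of $\cT(P)$ with the
space of maps of simplicial spaces $NP\to\cS_\bullet$, naturally in $P$.
\end{lem}

\begin{proof}
The nerve $NP$ is the homotopy colimit of the $NP_s$. Indeed, the elements $s$
for which $P_s$ contains a given chain form a poset with a largest element.
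So both sides are the limits of their values on the $P_s$, and we may assume
that $P$ has a least element $s$. Put $P'=P\setminus\{s\}$. Then
$\cT(P)=\cT_s=\Sh(P')$. On the other side, $NP$ is the cone on $NP'$ and
$\cS_0$ is a point. A map $NP\to\cS_\bullet$ is therefore a map
$NP'\to\cS_{1+\bullet}$. Since $\cS_{1+m}$ is naturally the space of functors
$[m]\to\Perf$, this too is an object of $\Sh(P')$. Both identifications send
$F$ to the cone of $F(s)\to F$.
\end{proof}

Thus $\cG\in\cT(K)$ has a \emph{classifying map} $|K|\to|\cS|$. If $\cG$ comes
from an object of $\Sh(K)$, this map is null-homotopic. Indeed, it then
factors through the classifying space of the category $\Perf$, which has a
zero object.

\begin{prop}\label{p:vanish}
Let $K$ be a PL triangulation of $S^{4k+1}$ and let $\cG\in\cT(K)$. The form
$\int\tr(ab)$ on $H^{2k}(S^{4k+1};\cE)$ has signature zero.
\end{prop}

\begin{proof}
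The group $K_{4k}(\ff)$ is torsion by Borel's theorem \cite{Bo}. So for some
$m\ge1$, the classifying map on $m$ copies of $K$ extends over the manifold
$Z$ obtained by removing $m$ open balls from $S^{4k+2}$. Triangulate $Z$ so
that each boundary sphere is $K$.

We make the extension simplicial. Represent $\cS_\bullet$ by a Reedy fibrant
bisimplicial set, and let $Y_\ell$ be the set of vertices of $\cS_\ell$. By
fibrancy, any map from a simplicial set to $\cS_\bullet$ is represented by a
map to $Y$. Also by fibrancy, for each $q$ the simplicial set formed by the
$q$-simplices of the $\cS_\ell$ maps to $Y$ by a trivial fibration. Hence
$|Y|\simeq|\cS|$. Since $\operatorname{Ex}^\infty Y$ is a Kan complex and $NZ$
is finite, the boundary map extends to a map $NZ\to\operatorname{Ex}^jY$ for
some $j$. Its adjoint is a map $NZ'\to Y$, where $Z'$ is the $j^{\rm th}$
barycentric subdivision. On the boundary, it is the original map composed with
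the map that takes a simplex to its carrier. Lemma~\ref{l:class} now gives an
object of $\cT(Z')$ that restricts to a subdivision of $\cG$ on each boundary
sphere.

Attach a collar and extend this object by pullback. Let $Z^\circ$ be the
interior of the result. On the open collar, $\cE$ and $\tr$ are pulled back
from those of $\cG$. Write $H^*_\partial$ for the sum of $m$ copies of
$H^*(S^{4k+1};\cE)$. We obtain a finite exact sequence
\[
\cdots\to H^{2k}_c(Z^\circ;\cE)\to H^{2k}(Z^\circ;\cE)\to H^{2k}_\partial
\to H^{2k+1}_c(Z^\circ;\cE)\to H^{2k+1}(Z^\circ;\cE)\to\cdots.
\]
By Lemma~\ref{l:trace}, the dimensions of its terms are symmetric about
$H^{2k}_\partial$. The maps into and out of that term therefore have equal
rank, so the image of $H^{2k}(Z^\circ;\cE)$ is half-dimensional. It is also
isotropic: for $a$ and $b$ in it, the class
$\tr(ab)\in H^{4k+1}(\partial Z;\ff)$ extends over $Z$ and integrates to zero.
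Hence $m$ times the signature vanishes.
\end{proof}

\subsection{Legendrian fillings}\label{ss:fill}

Let $\Gamma\subset\ff^\times$ be a finitely generated subgroup. A
\emph{structure} on a Legendrian is a lift of its Gauss map to $\tU$, together
with a rank one local system with monodromy in $\Gamma$. It determines an
orientation and, by (S3), a simple microsheaf. A closed Legendrian
$L\subset S^*\rr^{n+1}$ with a structure has a class in
$\Omega_n(\tU\times B\Gamma)$, the bordism group of manifolds whose stable
tangent bundle is lifted along $\tU\times B\Gamma\to\tU\to BO$.

Write $(x,t)$ for coordinates on $\rr^{n+1}\times\rr$, and regard $S^{n+2}$ as
its one-point compactification.

\begin{lem}\label{l:fill}
Suppose that the class of $L$ vanishes. After a $C^\infty$-small isotopy
making $L$ generic, there is a connected Legendrian
$\Sigma\subset S^*\rr^{n+2}$ with the following properties.
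\begin{enumerate}
\item Over $\{t\le1\}$ it is the product $L\times(-\infty,1]$, and over
$\{t\ge1\}$ it is compact. The structure on $L$ extends over $\Sigma$.
\item There is a PL triangulation $K$ of $S^{n+2}$ for which the simple
microsheaf on $\Sigma$ is, locally on $\rr^{n+2}$, the microlocalization of a
$K$-constructible sheaf with perfect stalks. It can be chosen compatible with
finitely many given subanalytic subsets of $\{t\le1\}\cup\{\infty\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a null-bordism $W$, made connected by connected sums. As $\dim W=n+1$,
the product embedding of a collar of $\partial W$ extends to a map of $W$ into
$S^*(\rr^{n+1}\times[3,\infty))\simeq S^{n+1}$. The structure gives a stable
isomorphism between $TW\otimes\cc$ and the pullback of the contact
distribution. These bundles have complex rank $n+1$, so we are in the stable
range and obtain a formal Legendrian immersion. Gromov's relative
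$h$-principle \cite[Chapter 16]{EM} deforms it to a Legendrian immersion,
which is an embedding after a perturbation. Adding $L\times(-\infty,3]$ gives
a Legendrian satisfying (1).

Next we arrange subanalyticity. Double the part $\{t\ge0\}$ by reflection, and
perturb the double to a generic closed Legendrian $\Sigma'$. Near $1\le t\le2$
it is the trace of a small Legendrian isotopy, and we replace $L$ by its slice
at $t=1$. Choose a smooth function $h$ with $h(t)=1$ for $t\le1$, $h'(t)>0$
for $t>1$, and $h(t)=t$ for $t\ge2$. Set
\[
\Sigma=\{(x,t;\xi,h'(t)\tau):(x,h(t);\xi,\tau)\in\Sigma'\}.
\]
This is a smooth Legendrian close to the first one. It satisfies (1), and
$\pi|_\Sigma$ is finite.

Let $\Phi$ be the homeomorphism that is the identity for $t\le1$ and is
$(x,t)\mapsto(x,h(t))$ for $t\ge1$. Consider a sheaf on an open set with
microsupport in $\Sigma$. On $\{t>1\}$, its image under $\Phi$ has
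microsupport in $\Sigma'$. On $\{t<1\}$, it has microsupport in $L\times\rr$.
The hyperplane $\{t=1\}$ is noncharacteristic, so the restriction to it has
microsupport in $L$. By (S2), all such sheaves are constructible for the
preimage $K$ under $\Phi$ of a single subanalytic triangulation, which is PL
by \cite{SY}. Local lifts of the microsheaf exist by (S2). After taking the
cone of a map from a constant sheaf, such a lift has one vanishing stalk, and
hence has perfect stalks.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sheaf}}

We may assume that $L$ is connected.

\emph{Step 1: a null-bordant Legendrian.}
Choose lifts of the Gauss maps of $L$ and $L^a$ that induce the given
orientations. By (S3), after shifting $F$ and $D'F$, their microlocalizations
are $r$ copies of the microsheaves of structures with local systems $V$ and
$V'$. The microsheaves determined by the lifts alone are defined over $\zz$,
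so $V\otimes V'$ has monodromy in $\{\pm1\}$. Let $\Gamma$ be generated by all
these monodromies.

We have $\Omega_n(\tU\times B\Gamma)\otimes\qq=H_n(\tU\times B\Gamma;\qq)$.
The rational cohomology of $\tU\times B\Gamma$ is an exterior algebra. Its
generators are classes of degree $1$ from $\Gamma$ and classes of degrees
$5,9,13,\dots$ from $U/O$, the latter being transgressions of odd Chern
classes. Passing from $L$ to $L^a$ inverts the monodromy up to sign and
conjugates the Gauss map, so it negates every generator. A monomial of degree
$4k-1$ has an odd number of factors. Therefore $[L]+[L^a]$ is torsion, say of
order $m$.

Let $F'$ be the sum of $m$ translates of each of the two shifted sheaves,
supported in disjoint balls, and let $L'$ be its microsupport. Then
\begin{equation}\label{e:double}
\sign F'=2m\sign F,\qquad\delta(L')=2m\,\delta(L).
\end{equation}
Apply Lemma~\ref{l:fill} to $L'$, moving $F'$ along by (S4). Let $W$ be the
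part of $\Sigma$ over $\{t\ge\frac12\}$, oriented so that $\partial W=L'$. The
complex framing extends over $W$, so $\delta(L')=\sign W$.

\emph{Step 2: closing up.}
Over $\{t<1\}$ take the microlocalization of $F'\boxtimes\ff_{[0,\infty)}$.
Over $\{t>0\}$ take $r$ copies of the simple microsheaf on $\Sigma$. These
agree over $\{0<t<1\}$, and they glue to a microsheaf on $S^*S^{4k+1}$ that
vanishes near $\infty$. By Lemmas~\ref{l:fill} and~\ref{l:micro}, it defines
an object $\cG\in\cT(K)$. Let $\cE$ be its endomorphism sheaf, and put
$\tau=\int\tr$.

Let $U_-=\{t<\frac12\}$ and $U_+=\{t>\frac12\}$. Let $H_\pm$ be the image of
$H^{2k}_c(U_\pm;\cE)$ in $H^{2k}(S^{4k+1};\cE)$. By Lemma~\ref{l:trace},
$H_-^\perp$ is the kernel of restriction to $U_-$. Since $\cE$ is a product
near $t=\frac12$, this is also the kernel of restriction to
$\overline{U}_-$, which is $H_+$. Thus $H_-\cap H_+$ is isotropic with
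orthogonal complement $H_-+H_+$, and the total signature is the sum of the
signatures on $H_-$ and $H_+$. By Proposition~\ref{p:vanish}, the forms
$\tau(ab)$ on $H_c^{2k}(U_-;\cE)$ and $H_c^{2k}(U_+;\cE)$ have opposite
signatures.

\emph{Step 3: the upper half.}
By Lemma~\ref{l:micro} and (S3),
\[
H^*(U_+;\cE)=H^*(W)\otimes M_r(\ff),\qquad
H^*_c(U_+;\cE)=H^*(W,\partial W)\otimes M_r(\ff),
\]
compatibly with products. On $H^{4k}_c(U_+;\cE)\cong M_r(\ff)$, the functional
$\tau$ is nonzero and kills commutators, by Lemma~\ref{l:trace}. So it equals
$\nu\int_W\Tr$ for some $\nu\ne0$. The form $\Tr(XY)$ is positive on symmetric
matrices and negative on skew ones, so it has signature $r$. Hence $\tau/\nu$
has signature $r\sign W$ on the upper half.

\emph{Step 4: the lower half.}
Let $I$, $A$ and $C$ refer to $F'$. Since
$D'\ff_{[0,\infty)}=\ff_{(0,\infty)}$, on $U_-$ the terms of \eqref{e:tri} are
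\[
\cI=(D'F'\otimes F')\boxtimes\ff_{(0,1/2)},\qquad
\cH=\sHom(F',F')\boxtimes\ff_{[0,1/2)}.
\]
The sheaf $\ff_{(0,1/2)}$ has no cohomology on $(-\infty,\frac12)$. So the
algebra of sections of $\cE$ over $U_-$, or equally over $\overline{U}_-$, is
$A$. Restriction to $\{t=\frac12\}$ is the map $A\to C$. Hence
$H^*_c(U_-;\cE)=H^*(I)$ as rings.

Let $d_\pm\colon H^n(C)\to H_c^{4k}(U_\pm;\cE)$ be the connecting maps, so
that $d_-=d$. By exactness, $d_-c+d_+c$ vanishes in $H^{4k}(S^{4k+1};\cE)$.
Stokes' formula then gives
\[ \tau(dc)=-\tau(d_+c)=-\nu\int_{L'}\Tr c. \]
Thus $-\tau/\nu$ satisfies Lemma~\ref{l:lambda}(b), and its form is symmetric.
Its signature on the lower half is therefore $\sign F'$.

Steps 2--4 give $\sign F'=r\sign W=r\,\delta(L')$. The theorem follows from
\eqref{e:double}. \qed

\appendix
\section{Framings and the Unit Map}\label{s:fr}

Framed manifolds define a map $\pi_n^s\to\Omega_n(\tU)$. Let
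$u\colon\pi_n^s\to K_n(\ff)$ be induced by the unit of the $K$-theory
spectrum.

\begin{prop}\label{p:unit}
Let $F$ be admissible of rank one, with $\mu F$ the microsheaf determined by a
lift of the Gauss map of $L$. If $[L]\in\Omega_n(\tU)$ is the image of
$x\in\pi_n^s$, then $u(x)=0$.
\end{prop}

\begin{proof}
We first represent $-x$ by a covering of a hypersurface. Let
$\mathfrak{S}_q$ be the symmetric group. The Barratt--Priddy--Quillen map
$B\mathfrak{S}_\infty\to\Omega^\infty_0S^\infty$ is a homology equivalence, so
its suspension is a homotopy equivalence. The suspension of $-x$ therefore
lifts to a map from $S^{n+1}$ to the suspension of some $B\mathfrak{S}_q$.
Transversality gives a closed cooriented hypersurface $Y\subset\rr^{n+1}$,
which we take to be analytic, and a $q$-fold covering $\widetilde Y\to Y$.
Give both manifolds the hypersurface framing. On $B\mathfrak{S}_q$, the
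Barratt--Priddy--Quillen map is the cohomotopy transfer of $1$, minus $q$
\cite{KP}. Hence $[\widetilde Y]-q[Y]=-x$. Each component of $Y$ bounds a
domain, so $[\widetilde Y]=-x$.

Immerse $\widetilde Y$ in a tubular neighborhood $Y\times\rr$ as the graph
$s=f$ of a generic function. Let $L_1$ be its conormal lift, placed far from
$L$. Then $L\sqcup L_1$ is null-bordant. By Lemmas~\ref{l:fill}
and~\ref{l:micro}, after a small isotopy, the corresponding object of $\cT$ on
$S^{n+1}$ extends over the ball $\{t\ge0\}\cup\{\infty\}$. Its class in
$\pi_{n+1}|\cS|=K_n(\ff)$ is therefore zero. This class is the sum of
contributions from $L$ and from $L_1$. The first vanishes by
Section~\ref{ss:class}, because it comes from the sheaf $F$.

After the isotopy, $L_1$ is still the conormal lift of a graph. By (S3), its
object is locally the sum of the sheaves $\ff_{\{s\ge f\}}$ over the sheets of
$\widetilde Y$. Scaling $f$ to zero gives an object over $S^{n+1}\times[0,1]$,
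and so a homotopy of classifying maps. It ends at
$V\boxtimes\ff_{\{s\ge0\}}$, where $V$ is the permutation local system on $Y$.
The classifying map of this last object collapses $S^{n+1}$ onto
$Y_+\wedge S^1$ and then applies the suspension of $V[1]\colon Y\to\cS_1$. Up
to sign, its class is the $K$-theory class of $V$ evaluated on the framed
fundamental class of $Y$. The unit map takes the transfer class of a covering
to the class of its permutation local system. So the contribution of $L_1$ is
$\pm u[\widetilde Y]=\mp u(x)$, and $u(x)=0$.
\end{proof}

\end{document}
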